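\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\NW}{\mathsf{NW}}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\Coeff}{\mathsf{Coeff}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\size}{size}
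\DeclareMathOperator{\poly}{poly}

\title{Derandomization from Algebraic Hardness:\\ All Hardness Levels, All Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a new construction of hitting sets for algebraic circuits from a hard polynomial. It proves the following, for an absolute constant $c$.
\begin{quote}
Let $P$ be a $k$-variate polynomial of individual degree less than $d$ over a perfect field. Suppose that $P$ has no circuit of size $s^{ck}$ or, in characteristic zero, only that it has none of size $s^{c}$. Then the coefficients of $P$ can be efficiently converted into a hitting set of size $(sd)^{ck}$ for $s$-variate polynomials of degree and circuit size at most $s$.
\end{quote}
Guo, Kumar, Saptharishi and Solomon showed that, in characteristic zero, an explicit constant-variate family of hardness $d^{\Omega(1)}$ yields hitting sets of polynomial size. Our result extends this to every characteristic. The previous bound in small characteristic, due to Andrews, was $s^{\exp(\exp(O(\log^* s)))}$.

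In characteristic zero the result holds for any number of variables and any level of hardness, and it reverses the Heintz--Schnorr construction of hard polynomials from hitting sets with only a polynomial loss. The underlying generator stretches $2k$ field elements to $n$, and the factor $n^{10k}$ in the hardness required by Guo et al.\ becomes a fixed polynomial in $n$ and $k$. If the hardness is measured by border complexity, the generator fools small circuits of arbitrary degree.
\end{abstract}

\section{Introduction}

An algebraic circuit builds a polynomial from variables and field constants by additions and multiplications. Two basic problems about this model are to prove that explicit polynomials need large circuits, and to decide deterministically whether a given circuit computes zero. The second is polynomial identity testing (PIT). Progress on either problem gives progress on the other, and this paper is about how much is lost in passing from lower bounds to identity tests.

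We write $\size(P)$ for the circuit complexity of $P$, and $\cC(n,D,s)$ for the set of $n$-variate polynomials $C$ with $\deg C\le D$ and $\size(C)\le s$.

\begin{definition}[Hitting sets and generators]
Let $\cC$ be a set of $n$-variate polynomials. A set of points $\cH$ is a \emph{hitting set} for $\cC$ if no nonzero member of $\cC$ vanishes on all of $\cH$. A tuple $G$ of $n$ polynomials in $\ell$ variables is a \emph{hitting-set generator} (HSG) for $\cC$, with \emph{seed length} $\ell$, if $C\circ G\ne0$ for all nonzero $C\in\cC$.
\end{definition}

One direction of the connection loses very little. Heintz and Schnorr~\cite{HS80} and Agrawal~\cite{Agr05} observed that a hitting set with $N$ points gives a hard polynomial with slightly more than $N$ coefficients: take any nonzero low-degree polynomial that vanishes on it. An ideal converse would turn a polynomial with $N$ coefficients and hardness $S$ into a hitting set of size $\poly(N)$ for circuits of size $S^{\Omega(1)}$. For Boolean circuits such a converse is known, both for $S=N^{\Omega(1)}$~\cite{IW97} and for all $S$~\cite{SU05,Uma03}.

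\paragraph{Fields and explicitness.}
We work over a perfect field $\F$. This includes all fields of characteristic zero, all finite fields and all algebraically closed fields. As in~\cite{And20}, any other field can be treated by measuring hardness over its perfect closure. In positive characteristic our hitting sets and generators may be defined over a finite extension of $\F$, of degree logarithmic in the size of the hitting set; for small finite fields an extension is unavoidable. A family $\{P_d\}$ with a constant number of variables and $\deg P_d=d$ is \emph{explicit} if the coefficients of $P_d$ can be listed in time $\poly(d)$.

\subsection{Prior constructions of generators}

\paragraph{Generators from designs.}
Kabanets and Impagliazzo~\cite{KI04} carried the Nisan--Wigderson generator~\cite{NW94} over to algebraic circuits. In characteristic zero, a $k$-variate multilinear polynomial of hardness $s^{O(1)}$ gives them an HSG for $\cC(s,s,s)$ with seed length $O(k^2/\log s)$. The square comes from the size of the combinatorial design. This is also the generator that has been applied to the recently announced superpolynomial lower bounds for the permanent; see Goel~\cite{Goe26}.

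\paragraph{Generators from constant-variate hardness.}
Guo, Kumar, Saptharishi and Solomon~\cite{GKSS22} obtained the first complete derandomization of PIT from an algebraic circuit lower bound. Their generator consists of the first terms of the Taylor expansion of a $k$-variate polynomial $P$ of degree $d$, and has seed length $2k$. In characteristic zero it is an HSG for $\cC(n+1,D,s)$ provided that
\begin{equation}\label{eq:gkss}
\size(P)>s\cdot D\cdot d^3\cdot n^{10k}.
\end{equation}
For constant $k$, an explicit family of hardness $d^\delta$ then gives hitting sets of size $s^{O(k^2/\delta^2)}$. The factor $n^{10k}$ confines the method to small $k$, and their derandomization theorem is stated for $k=o(\sqrt{\log d})$. They ask for a lossless construction, in which hardness $d^{\Omega(k)}$ fools circuits in $\cC(s,s,s)$ with $s=d^{\Omega(k)}$. A more general question is the following.

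\begin{question}\label{q:k}
Is there a generator with seed length $O(k)$ whose hardness requirement is polynomial in all parameters, including $k$?
\end{question}

\paragraph{Small characteristic and bootstrapping.}
In characteristic $p$, the usual reconstruction arguments produce a circuit for a power $P^{p^j}$ of the hard polynomial, and it is not known in general how to remove the exponent. Andrews~\cite{And20} showed how to remove it when there are few variables. Combining this with the bootstrapping theorems of~\cite{AGS19,KST19}, he obtained hitting sets of size $s^{\exp(\exp(O(\log^*s)))}$ from explicit constant-variate families of hardness $d^{\Omega(1)}$. The following question from~\cite{GKSS22} remained open.

\begin{question}\label{q:p}
Does constant-variate hardness give hitting sets of polynomial size in small characteristic?
\end{question}

In a different direction, Andrews, Kush and Tell~\cite{AKT25} derive PIT algorithms from lower bounds against uniform models. We consider only non-uniform lower bounds and hitting sets.

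\subsection{Our Results}

We answer both questions affirmatively with one construction.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $c$ such that the following holds for every perfect field $\F$ and all integers $k\ge1$ and $d,s\ge2$. Let $P$ be a $k$-variate polynomial over $\F$ of individual degree less than $d$. Assume that either
\begin{enumerate}
\item[(i)] the characteristic of $\F$ is zero or larger than $s$, and $\size(P)>s^c$; or
\item[(ii)] the characteristic is arbitrary, and $\size(P)>s^{ck}$.
\end{enumerate}
Then a hitting set for $\cC(s,s,s)$ of size at most $(sd)^{ck}$ can be computed from the coefficients of $P$ using $(sd)^{ck}$ field operations.
\end{theorem}

Over $\mathbb{Q}$ and over finite fields, the algorithm is deterministic and its bit complexity is polynomial in $(sd)^k$ and the input length. Taking $k$ constant settles Question~\ref{q:p}.

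\begin{corollary}[Complete derandomization in every characteristic]\label{cor:const}
Fix $k\ge1$ and $0<\delta\le1$. Let $\{P_d\}$ be an explicit $k$-variate family over a perfect field, with $\deg P_d=d$ and $\size(P_d)\ge d^\delta$ for all large $d$. Then $\cC(s,s,s)$ has explicit hitting sets of size $s^{O(k^2/\delta)}$. In characteristic zero the size is $s^{O(k/\delta)}$.
\end{corollary}

Theorem~\ref{thm:main} places no restriction on how $k$, $d$ and $s$ are related. Here are three other cases.
\begin{itemize}
\item Over every perfect field, a univariate polynomial of degree $N$ and hardness $S$ gives a hitting set of size $\poly(N)$ for circuits of size and degree $S^{\Omega(1)}$, whatever $S$ is.
\item In characteristic zero, a $k$-variate multilinear polynomial of hardness $s^{c}$ gives a hitting set of size $s^{O(k)}$, in place of the $s^{O(k^2/\log s)}$ of~\cite{KI04}.
\item In characteristic zero, hardness $d^{\Omega(k)}$ gives a hitting set of size $s^{O(k)}$ for $\cC(s,s,s)$ with $s=d^{\Omega(k)}$. This is the lossless behaviour asked for in~\cite{GKSS22}.
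\end{itemize}
Part (i) is a tight converse to the Heintz--Schnorr construction, in the sense that passing from a hitting set to a hard polynomial and back changes the parameters only polynomially (Section~\ref{sec:boot}).

The generator behind part (i) answers Question~\ref{q:k}.

\begin{theorem}[The generator]\label{thm:gen}
There is an absolute constant $c$ such that the following holds for all $n,d\ge2$ and $k,D,s\ge1$. Let $\F$ be a perfect field of characteristic zero or larger than $D$, and let $P$ be a $k$-variate polynomial of individual degree less than $d$. If
\[
\size(P)>s\cdot(nDdk)^c,
\]
then the map $\Gen_P$ of Definition~\ref{def:gen} is an HSG for $\cC(n,D,s)$. It has seed length $2k$ and degree $\poly(n,d,k)$, and can be evaluated with $d^k\poly(n,d,k)$ field operations.
\end{theorem}

Compared with \eqref{eq:gkss}, the exponents of $D$ and $d$ are larger constants, and the exponent of $n$ no longer depends on $k$.

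The bootstrapping theorem of~\cite{GKSS22}, in which one point is saved from the trivial grid, also extends to all characteristics and, in characteristic zero, to all $k$.

\begin{corollary}[Bootstrapping]\label{cor:boot}
Let $\F,c,k,d,s$ be as in Theorem~\ref{thm:main}. Put $S=s^c$ if the characteristic is zero or larger than $s$, and $S=s^{ck}$ otherwise. Suppose we are given a hitting set $\cH\subseteq\F^k$, with $|\cH|\le d^k-1$, for the $k$-variate polynomials of individual degree less than $d$ and size at most $S$. Then we can compute, with $(sd)^{O(k)}$ field operations, a hitting set of size $(sd)^{ck}$ for $\cC(s,s,s)$.
\end{corollary}

Finally, Guo et al.\ suggested that, for their generator, border hardness should remove the dependence on the degree $D$. We prove this for our generator.

\begin{theorem}[Circuits of arbitrary degree]\label{thm:border}
There is an absolute constant $c$ such that the following holds over every algebraically closed field of characteristic zero, for all $n,d\ge2$ and $k,s\ge1$. If a $k$-variate polynomial $P$ of individual degree less than $d$ has border complexity greater than $s\cdot(ndk)^c$, then $\Gen_P$ is an HSG for all $n$-variate polynomials of size at most $s$.
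\end{theorem}

\subsection{An overview of the proof}

The construction eliminates the variables of $P$ one at a time. At every stage it holds a vector of $w=\poly(n,d)$ polynomials in the remaining variables, starting from $(P,0,\ldots,0)$. Expanding these in powers of the next variable gives a table $f$ of $wd$ polynomials in one variable fewer. We encode $f$ with a Reed--Solomon code and run the Nisan--Wigderson generator on the codeword, treating it as a truth table whose entries happen to be polynomials. The seed of this step is a string of $O(\log(nd))$ bits.

\paragraph{Compressing the table.}
Suppose that a nonzero circuit $C$ vanishes on all the resulting outputs. The hybrid argument then finds a list of $w$ codeword entries, the \emph{advice}, from which many other entries can be obtained as roots of $C$. Erasure decoding recovers all of $f$. So a table of $wd$ polynomials has been reduced to $w$ polynomials, and we can pass to the next variable with the advice as the new vector.

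The advice depends on $C$, which the generator does not know. However, there are only $\poly(n,d)$ possible advice lists at each stage, so the generator can try them all at the cost of one seed variable. Together with the $k$ variables of $P$, this accounts for the seed length $2k$.

\paragraph{The reconstruction.}
If $C$ vanishes at every stage, then after $k$ stages the advice consists of field constants. Undoing the stages in reverse order gives a circuit for $P$. We maintain all homogeneous components around one well-chosen point, so each stage only \emph{adds} polynomially many gates to the circuit built so far. The total size is therefore polynomial in $k$.

\paragraph{Small characteristic.}
In characteristic $p$, root extraction yields $g^q$ in place of the root $g$, where $q\le D$ is a power of $p$. After an automorphism is applied to the constants, $g^q$ becomes $g(\z^q)$. Each stage performs just one round of root extractions, so we end with a circuit for
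\[
Q(\z_1,\z_2^q,\ldots,\z_m^{q^{m-1}}),
\]
where $Q$ is the polynomial given to the generator and $m$ is the number of stages. This is a Kronecker substitution in base $q$. We therefore let $Q$ be the polynomial obtained from $P$ by splitting its exponents into base-$q$ digits. Identifying the blocks $\z_r$ then gives $P$ itself, and no $p$-th root of a circuit is ever taken.

\paragraph{Relation to earlier techniques.}
Designs and the algebraic hybrid argument are from~\cite{NW94,KI04}. Encoding a table before applying the Nisan--Wigderson generator is as in Trevisan's extractor~\cite{Tre01}. Recursing on the advice of a failed generator is an idea of Impagliazzo, Shaltiel and Wigderson~\cite{ISW06}, and layer-by-layer compression appears in~\cite{CT21,AKT25}. Keeping homogeneous components so that the cost is additive follows~\cite{GKSS22}. Our root-finding lemmas are versions of Kaltofen's Hensel lifting~\cite{Kal89} and of B\"urgisser's perturbation argument~\cite{Bur04}. Splitting exponents modulo $p$ and taking $p$-th roots of constants are used in~\cite{And20}. What is new here is to run the recursion on tables of polynomials, where one choice of advice serves for all values of the remaining variables, and to absorb the Frobenius powers into the Kronecker substitution.

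\section{Notation and preliminaries}

Logarithms are to base $2$, and $[n]=\{1,\ldots,n\}$. For a tuple of variables $\z$, we write $\z^q$ for the tuple of their $q$-th powers. For a degree bound $D\ge1$, let $q(D)$ be $1$ in characteristic zero, and the largest power of $p$ not exceeding $D$ in characteristic $p$. Thus $q(D)=1$ also when $p>D$. All implied constants are absolute.

\subsection{Algebraic circuits}

The inputs of a circuit are variables and field constants. Each gate computes either a product or a linear combination of two earlier values. The size is the number of gates, and a circuit may have several outputs. Other standard conventions change the size only polynomially.

\begin{lemma}[{\cite[Proposition 4.1]{Bur00}}]\label{lem:ext}
If a polynomial over $\F$ has a circuit of size $S$ over an extension of degree $r$, then it has a circuit of size $O(r^3S)$ over $\F$.
\end{lemma}

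\begin{lemma}\label{lem:frob}
Let $\F$ be perfect, and let $q$ be $1$ or a power of its characteristic. If a circuit of size $S$ computes $h_1^q,\ldots,h_t^q\in\F[\z]$, then a circuit of size $S$ computes $h_1(\z^q),\ldots,h_t(\z^q)$.
\end{lemma}
\begin{proof}
The map $\sigma(\alpha)=\alpha^q$ is an automorphism of $\F$. Extend it to $\F[\z]$ by fixing the variables. Then $h^q=\sigma(h(\z^q))$ for every $h$. Apply $\sigma^{-1}$ to all constants in the circuit.
\end{proof}

\subsection{PIT preliminaries}

The first lemma is standard and follows by fixing one variable at a time.

\begin{lemma}\label{lem:grid}
Let $R$ be an integral domain containing $\F$, and let $\Omega\subseteq\F$ be finite. A nonzero polynomial in $R[x_1,\ldots,x_n]$ of individual degree less than $|\Omega|$ is nonzero at some point of $\Omega^n$.
\end{lemma}

\begin{lemma}[Designs, after \cite{NW94}]\label{lem:design}
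If $n\le2^b$, then in time $2^{O(b)}$ one can find sets $S_1,\ldots,S_n\subseteq[16b]$ of size $2b$ with $|S_i\cap S_j|\le b$ for all $i\ne j$.
\end{lemma}
\begin{proof}
There are $64^b$ words in $[8]^{2b}$. At most $\binom{2b}{b}8^b\le32^b$ of them agree with a given word in $b$ or more positions. So a greedy search finds $2^b$ words, any two of which agree in fewer than $b$ positions. Take the graphs of $n$ of these words, as subsets of $[2b]\times[8]$.
\end{proof}

\subsection{Homogenisation around a point}\label{sec:hom}

Fix a point $\va$ and a degree bound $\Delta$. For $h\in\F[\z]$ of degree at most $\Delta$, define $h_{(j)}\in\F[\z]$ by
\[
\widetilde h:=h(\va+\eps(\z-\va))=\sum_{j=0}^{\Delta}h_{(j)}\,\eps^j,
\]
and put $\Hom(h)=(h_{(0)},\ldots,h_{(\Delta)})$. For a vector $v$, let $\Hom(v)$ be the concatenation of these lists over the entries of $v$. The map $h\mapsto\widetilde h$ is an $\F$-algebra homomorphism. Hence $h\mapsto h_{(j)}$ is linear, and
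\begin{equation}\label{eq:hom}
h_{(0)}=h(\va),\qquad \sum_jh_{(j)}=h,\qquad (hh')_{(j)}=\sum_{l=0}^jh_{(l)}h'_{(j-l)}.
\end{equation}
Moreover, $h_{(j)}$ involves only variables that occur in $h$.

\subsection{The Generator}\label{sec:gen}

We define the generator for a polynomial whose variables are grouped in blocks. Let $\z=(\z_1,\ldots,\z_m)$, where each block $\z_r$ has $\kappa$ variables. Let $Q\in\F[\z]$ have individual degree less than $\beta$, where $\beta\ge2$, and let $n\ge2$ be the output length. Put
\[
B=\beta^\kappa,\qquad b=\lceil\log(n^2B)\rceil,\qquad w=n2^b,\qquad L=wB,\qquad u=16b,\qquad M=2^u.
\]
We will use the inequalities
\begin{equation}\label{eq:par}
nL\le2^{2b},\qquad L\le2n^3B^2,\qquad LB\le M\le(2n^2B)^{16}.
\end{equation}
Assume that $|\F|\ge\max(m,M)$. Let $S_1,\ldots,S_n\subseteq[u]$ be given by Lemma~\ref{lem:design}. For $y\in\{0,1\}^u$, let $y|_{S_i}\in\{0,1\}^{2b}$ list the bits of $y$ at the positions in $S_i$, in increasing order.

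\paragraph{One stage.}
Fix distinct elements $\alpha_\xi\in\F$ for $\xi\in\{0,1\}^{2b}$. For a vector of polynomials $f=(f_0,\ldots,f_{L-1})$, define
\[
\widehat f(\xi)=\sum_{j=0}^{L-1}\alpha_\xi^{\,j}f_j,
\qquad
\NW_y(f)=\bigl(\widehat f(y|_{S_1}),\ldots,\widehat f(y|_{S_n})\bigr).
\]
Any $L$ of the values $\widehat f(\xi)$ determine $f$ through an inverse Vandermonde matrix over $\F$.

Let $\cT$ be the set of pairs $\tau=(i,\rho)$ with $i\in[n]$ and $\rho\in\{0,1\}^{[u]\setminus S_i}$. Then $|\cT|=n2^{u-2b}\le M$. For $\xi\in\{0,1\}^{2b}$, let $\tau[\xi]\in\{0,1\}^u$ be the string that equals $\xi$ on $S_i$ and $\rho$ elsewhere. For $j<i$, the string $\tau[\xi]|_{S_j}$ takes at most $2^b$ values as $\xi$ varies. So the set
\[
W_\tau=\bigl\{\tau[\xi]|_{S_j}\;:\;j<i,\ \xi\in\{0,1\}^{2b}\bigr\}
\]
has at most $w$ elements. The \emph{advice} $\Adv_\tau(f)$ is the vector $(\widehat f(\xi'))_{\xi'\in W_\tau}$, padded with zeros to length $w$. Both $\NW_y$ and $\Adv_\tau$ are given by matrices over $\F$.

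Finally, let $v$ be a vector of $w$ polynomials in $\z_r,\ldots,\z_m$, of individual degree less than $\beta$. Write each entry as a combination of the $B$ monomials $\z_r^{\ve}$ with $\ve\in\{0,\ldots,\beta-1\}^\kappa$. Let $\Coeff_r(v)\in\F[\z_{r+1},\ldots,\z_m]^L$ be the list of all the coefficients, in a fixed order.

\begin{definition}[The generator]\label{def:gen}
For $r\in[m]$ and $\pi=(\tau_1,\ldots,\tau_{r-1})\in\cT^{r-1}$, define recursively
\[
v_{\emptyset}=(Q,0,\ldots,0),\qquad f_\pi=\Coeff_r(v_\pi),\qquad v_{(\pi,\tau)}=\Adv_\tau(f_\pi).
\]
For $y\in\{0,1\}^u$, put $G_{\pi,y}=\NW_y(f_\pi)$. Identify each of $[m]$, $\cT$ and $\{0,1\}^u$ with a subset of $\F$, and let $\lambda_r$, $\lambda_\tau$ and $\lambda_y$ be the corresponding Lagrange basis polynomials. Define
\[
\Gen_Q=\sum_{r=1}^m\ \sum_{\pi\in\cT^{r-1}}\ \sum_{y}\lambda_r(t_0)\,\lambda_{\tau_1}(t_1)\cdots\lambda_{\tau_{r-1}}(t_{r-1})\,\lambda_y(t_r)\cdot G_{\pi,y}.
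\]
Unless stated otherwise, the blocks are single variables.
\end{definition}

Each $G_{\pi,y}$ is a specialization of $\Gen_Q$. The variables of $\Gen_Q$ are $\z_2,\ldots,\z_m$ and $t_0,\ldots,t_m$, so for $\kappa=1$ the seed length is $2m$. Its individual degree is less than $\max(m,M)$. To evaluate it, use linearity and run the recursion once, with the matrices $\sum_\tau\lambda_\tau(t_r)\Adv_\tau$ and $\sum_y\lambda_y(t_r)\NW_y$ at stage $r$. This takes $B^m\poly(n,B,m)$ operations.

For hitting sets we use the maps $G_{\pi,y}$ directly. Given $D$, take $\Omega\subseteq\F$ of size $D\beta$ and let $\cH_Q$ be the union of the images of $\Omega^{\kappa m}$ under all the $G_{\pi,y}$. Then
\begin{equation}\label{eq:hs}
|\cH_Q|\le mM^m(D\beta)^{\kappa m},
\end{equation}
and $\cH_Q$ can be listed with a number of operations polynomial in the right-hand side. If $\deg C\le D$, then $C\circ G_{\pi,y}$ has individual degree less than $D\beta$. So by Lemma~\ref{lem:grid}, if $C$ vanishes on $\cH_Q$ then $C\circ G_{\pi,y}=0$ for all $\pi$ and $y$.

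\section{The Main Theorem}

The results of the introduction rest on the following reconstruction theorem. We keep the notation of Section~\ref{sec:gen}.

\begin{theorem}\label{thm:rec}
Let $D,s\ge1$, let $\F$ be a perfect field with more than $m^2DM$ elements, and let $q=q(D)$. Suppose that a nonzero $C\in\cC(n,D,s)$ satisfies $C\circ G_{\pi,y}=0$ for all $\pi$ and $y$. Then
\[
\size\Bigl(Q\bigl(\z_1,\z_2^q,\ldots,\z_m^{q^{m-1}}\bigr)\Bigr)=O\bigl(s\,D^4n^6B^6m^3\bigr).
\]
\end{theorem}

Put $\Delta=mB$. Since $\kappa(\beta-1)\le B$, all entries of the vectors $v_\pi$ and $f_\pi$, and their linear combinations, have degree at most $\Delta$.

\paragraph{Preprocessing: choosing the advice.}

\begin{claim}\label{clm:hyb}
Let $R=\F[\z]$, and let $f\in R^L$ satisfy $C(\NW_y(f))=0$ for all $y$. Then there are $\tau=(i,\rho)\in\cT$ and a set $I\subseteq\{0,1\}^{2b}$ of size $L$ with the following property. For each $\xi\in I$ there are entries $g_1,\ldots,g_{i-1}$ of $\Adv_\tau(f)$ and constants $c_{i+1},\ldots,c_n\in\F$ such that
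\[
H(Y)=C(g_1,\ldots,g_{i-1},Y,c_{i+1},\ldots,c_n)\in R[Y]
\]
is nonzero and has $\widehat f(\xi)$ as a root.
\end{claim}
\begin{proof}
For $0\le j\le n$, let $C_j^y\in R[x_{j+1},\ldots,x_n]$ be obtained from $C$ by substituting the first $j$ entries of $\NW_y(f)$. We have $C_0^y\ne0$ and $C_n^y=0$. Let $i(y)\ge1$ be the least $j$ with $C_j^y=0$.

Some value $i$ is taken by at least $2^u/n$ strings $y$. Group these strings by their restriction $\rho$ to $[u]\setminus S_i$. There are $2^{u-2b}$ groups, so one of them has at least $2^{2b}/n\ge L$ members. This gives $\tau=(i,\rho)$ and a set $I$ of $L$ strings $\xi$ with $i(\tau[\xi])=i$.

Fix $\xi\in I$ and let $y=\tau[\xi]$. For $j<i$, the polynomial $g_j=\widehat f(y|_{S_j})$ is an entry of $\Adv_\tau(f)$. By Lemma~\ref{lem:grid}, we can fix $x_{i+1},\ldots,x_n$ to constants so that $C_{i-1}^y$ stays nonzero. The result is $H(x_i)$. Since $y|_{S_i}=\xi$ and $C_i^y=0$, we have $H(\widehat f(\xi))=0$.
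\end{proof}

Start with $v^1=(Q,0,\ldots,0)$. For $r=1,\ldots,m$, put $f^r=\Coeff_r(v^r)$, apply the claim to $f^r$ to obtain $\tau_r$ and $I_r$, and put $v^{r+1}=\Adv_{\tau_r}(f^r)$. The claim applies because $f^r=f_{(\tau_1,\ldots,\tau_{r-1})}$. The entries of $v^r$ lie in $\F[\z_r,\ldots,\z_m]$, and those of $v^{m+1}$ are constants.

\paragraph{Preprocessing: choosing the centre.}
For each $r\in[m]$ and $\xi\in I_r$, let $g=\widehat{f^r}(\xi)$ and let $H$ be the polynomial given by the claim. Write
\[
H=(Y-g)^e\,U\qquad\text{with }1\le e\le D,\quad U\in\F[\z][Y],\quad U(g)\ne0.
\]
The polynomial $U(g)\in\F[\z]$ is the coefficient of $Y^e$ in $H(g+Y)$, so it has degree at most $D\Delta$. There are $mL$ such polynomials, and their product has degree at most $mLD\Delta\le m^2DM$ by \eqref{eq:par}. By Lemma~\ref{lem:grid}, there is a point $\va\in\F^{\kappa m}$ at which none of them vanishes. From now on, $\Hom$ is taken with respect to this $\va$ and $\Delta$.

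\paragraph{The reconstruction.}
We need one lemma, which is proved in Section~\ref{sec:root}.

\begin{lemma}[Root extraction]\label{lem:root}
Let $C\in\cC(n,D,s)$ and $q=q(D)$. Let $g_1,\ldots,g_{i-1},g\in\F[\z]$ have degree at most $\Delta$, and let $c_{i+1},\ldots,c_n\in\F$. Suppose that
\[
C(g_1,\ldots,g_{i-1},Y,c_{i+1},\ldots,c_n)=(Y-g)^e\,U,
\]
where $e\ge1$, $U\in\F[\z][Y]$, and $U(g)$ does not vanish at $\va$. Then there is a circuit $\Gamma$ over $\F$ of size $O(sD^4\Delta^2)$ which, given only $\Hom(g_1),\ldots,\Hom(g_{i-1})$ as inputs, outputs $g_{(0)}^q,\ldots,g_{(\Delta)}^q$.
\end{lemma}

Let $\Phi_r$ be the $\F$-algebra endomorphism of $\F[\z_r,\ldots,\z_m]$ that sends $\z_j$ to $\z_j^{q^{j-r}}$ for each $j\ge r$. It fixes $\z_r$, and
\begin{equation}\label{eq:phi}
\Phi_r(h)=(\Phi_{r+1}h)(\z^q)\qquad\text{for }h\in\F[\z_{r+1},\ldots,\z_m].
\end{equation}
We show by downward induction on $r$ that the list $\Phi_r(\Hom(v^r))$ has a circuit of size $(m+1-r)T$, where $T=O(sD^4L^2\Delta^2)$.

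\medskip\noindent\textbf{Base case ($r=m+1$).} The list consists of constants.

\medskip\noindent\textbf{Induction step.} We are given a circuit for $\Phi_{r+1}(\Hom(v^{r+1}))$, and we modify it in four steps.
\begin{enumerate}
\item \emph{Extract roots.} For each $\xi\in I_r$, attach the circuit $\Gamma$ of Lemma~\ref{lem:root} for $g=\widehat{f^r}(\xi)$. The polynomials $g_1,\ldots,g_{i-1}$ are entries of $v^{r+1}$, so the images of the inputs of $\Gamma$ under $\Phi_{r+1}$ are available. A circuit over $\F$ commutes with $\F$-algebra homomorphisms, so the outputs are $(\Phi_{r+1}(g_{(j)}))^q$ for $0\le j\le\Delta$. This adds $O(LsD^4\Delta^2)$ gates.

\item \emph{Move the exponent to the variables.} Apply Lemma~\ref{lem:frob} to the whole circuit. The size does not change. By \eqref{eq:phi}, the outputs become $\Phi_r(\Hom(\widehat{f^r}(\xi)))$ for $\xi\in I_r$.

\item \emph{Decode.} Each entry of $f^r$ is an $\F$-linear combination of the $L$ polynomials $\widehat{f^r}(\xi)$ with $\xi\in I_r$. The maps $h\mapsto\Phi_r(h_{(j)})$ are $\F$-linear, so $O(L^2\Delta)$ further gates give $\Phi_r(\Hom(f^r))$.

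\item \emph{Restore the block $\z_r$.} Each entry of $v^r$ is a sum of $B$ products of a monomial $\z_r^{\ve}$ and an entry of $f^r$. Every such monomial other than $1$ is a smaller one times a variable. So all the lists $\Hom(\z_r^{\ve})$ can be computed with $O(B\Delta)$ gates, and $\Phi_r$ fixes them. By the product rule in \eqref{eq:hom}, $O(L\Delta^2)$ further gates give $\Phi_r(\Hom(v^r))$.
\end{enumerate}
The four steps add $O(sD^4L^2\Delta^2)$ gates, which completes the induction.

The first entry of $v^1$ is $Q$. Adding the outputs $\Phi_1(Q_{(j)})$ over all $j$ gives $\Phi_1(Q)$, which is the polynomial in the theorem. The total size is $O(m\cdot sD^4L^2\Delta^2)=O(sD^4n^6B^6m^3)$ by \eqref{eq:par}. This proves Theorem~\ref{thm:rec}, given Lemma~\ref{lem:root}.\qed

\subsection{Proof of Lemma~\ref{lem:root}}\label{sec:root}

Let $R=\F[\z]$ and $J=q\Delta\le D\Delta$. Applying $h\mapsto\widetilde h$ to the coefficients of the given identity, we get
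\[
C(\widetilde g_1,\ldots,\widetilde g_{i-1},Y,c_{i+1},\ldots,c_n)=(Y-\widetilde g)^e\cdot\widetilde U .
\]
Expand the left-hand side as $\sum_jH_j\eps^j$, and the two factors on the right as $\sum_jA_j\eps^j$ and $\sum_jU_j\eps^j$, with $H_j,A_j,U_j\in R[Y]$. We represent these polynomials in $Y$ by their lists of coefficients. Note the following.
\begin{itemize}
\item $A_0=(Y-g(\va))^e$ and $U_0$ lie in $\F[Y]$. They are coprime, because $U_0(g(\va))$ is the value of $U(g)$ at $\va$.
\item $\deg_YA_j<e$ for $j\ge1$, since $(Y-\widetilde g)^e$ is monic. Also $e\le D$, and $\deg_YU_j\le D-e$ for all $j$.
\end{itemize}

The circuit $\Gamma$ first computes $H_0,\ldots,H_J$ by running the circuit for $C$ in the ring $R[\eps,Y]/(\eps^{J+1},Y^{D+1})$. The coefficients of the $\widetilde g_l$ are the inputs of $\Gamma$, and each gate of $C$ costs $O(J^2D^2)$ gates. Nothing is lost by the truncation in $Y$, since $\deg_YH_j\le D$.

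Next, $\Gamma$ computes $A_j$ and $U_j$ for $j\le J$. Consider the $\F$-linear map
\[
\mu:\F[Y]_{<e}\times\F[Y]_{\le D-e}\to\F[Y]_{\le D},\qquad \mu(A',U')=A'U_0+A_0U',
\]
where the subscripts bound the degree. If $\mu(A',U')=0$, then $A_0$ divides $A'$, which forces $A'=0$ and then $U'=0$. Both spaces have dimension $D+1$, so $\mu$ is invertible. The same matrix inverts $\mu$ when the coefficients lie in $R$. Comparing coefficients of $\eps^j$ gives
\[
(A_j,U_j)=\mu^{-1}\Bigl(H_j-\sum_{l=1}^{j-1}A_lU_{j-l}\Bigr)\qquad(j\ge1).
\]
The matrix of $\mu^{-1}$ is built into $\Gamma$ as constants. Running this recurrence up to $j=J$ costs $O(J^2D^2)$ gates.

Finally, write $e=q'e'$, where $q'$ is the largest power of the characteristic dividing $e$, or $q'=1$ in characteristic zero. Then $e'\ne0$ in $\F$, and $q'$ divides $q$ because $q'\le D$. We have $(Y-\widetilde g)^e=(Y^{q'}-\widetilde g^{\,q'})^{e'}$, and the coefficient of $Y^{e-q'}$ in this polynomial is
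\[
-e'\,\widetilde g^{\,q'}=-e'\sum_{j=0}^\Delta g_{(j)}^{q'}\,\eps^{jq'}.
\]
So $g_{(j)}^{q'}$ is $-1/e'$ times the coefficient of $Y^{e-q'}$ in $A_{jq'}$, which has been computed since $jq'\le J$. Raising these $\Delta+1$ values to the power $q/q'$ takes $O(D\Delta)$ gates. The total size is $O(sJ^2D^2)=O(sD^4\Delta^2)$.\qed

\subsection{Derandomization from hard polynomial families}

Theorem~\ref{thm:rec} needs more than $K=m^2DM$ field elements. In characteristic zero we use integers for all constants of the construction. In characteristic $p$ we use elements of $\F_{p^r}$, where $r$ is least with $p^r>K$, and we adjoin this field to $\F$ if necessary. The resulting field is perfect. By Lemma~\ref{lem:ext}, returning to $\F$ multiplies the size of the reconstructed circuit by $O(\log^3K)$, which is absorbed in all the bounds below.

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Take $Q=P$, $m=k$, $\kappa=1$ and $B=\beta=d$. Here $q(D)=1$. If a nonzero $C\in\cC(n,D,s)$ had $C\circ\Gen_P=0$, then it would vanish on every $G_{\pi,y}$, and Theorem~\ref{thm:rec} would give $\size(P)\le s(nDdk)^{O(1)}$. The seed length, degree and cost of evaluation were computed in Section~\ref{sec:gen}.
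\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\log(sd)\ge s^2$, output a grid of side $s+1$ in $s$ dimensions. It is a hitting set by Lemma~\ref{lem:grid}, and has $(s+1)^s\le2^{s^2}\le(sd)^k$ points. So assume that $k\log(sd)<s^2$. Put $n=D=s$, and let $X_1,\ldots,X_k$ be the variables of $P$.

\medskip\noindent\emph{Case (i).} Let $t=\lceil\log d/\log s\rceil$, so that $d\le s^t<sd$. Write the exponents of $P$ in base $s$. This gives a polynomial $Q$ of individual degree less than $s$, in variables $z_{j,l}$ with $j\in[k]$ and $0\le l<t$, which becomes $P$ under $z_{j,l}\mapsto X_j^{s^l}$. Take $m=kt$, $\kappa=1$ and $B=\beta=s$. Then
\[
m\log s<k\log(sd)<s^2,\qquad M=s^{O(1)},\qquad q(s)=1.
\]
Suppose that a nonzero $C\in\cC(s,s,s)$ vanishes on $\cH_Q$. Theorem~\ref{thm:rec} gives $\size(Q)\le s^{O(1)}$. The substitution costs $O(m\log s)$ gates, so $\size(P)\le s^{O(1)}$, contrary to the hypothesis when $c$ is large enough. Thus $\cH_Q$ is a hitting set, and by \eqref{eq:hs} its size is $s^{O(m)}\le(sd)^{O(k)}$.

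\medskip\noindent\emph{Case (ii).} By case (i), we may assume that the characteristic is a prime $p\le s$. Let $q=q(s)$. Then $2\le q\le s$ and $q^2\ge pq>s$. Let $m=\lceil\log d/\log q\rceil$, so that $d\le q^m<sd$ and $m\le s^2$.

Write the exponents of $P$ in base $q$, and put the $r$-th digits of all $k$ exponents in the block $\z_r$. This gives a polynomial $Q$ with $m$ blocks of $\kappa=k$ variables and individual degree less than $\beta=q$, such that
\[
P(\mathbf X)=Q\bigl(\mathbf X,\mathbf X^q,\ldots,\mathbf X^{q^{m-1}}\bigr).
\]
Here $B=q^k\le s^k$ and $M=q^{O(k)}$. Suppose that a nonzero $C\in\cC(s,s,s)$ vanishes on $\cH_Q$. Theorem~\ref{thm:rec} gives a circuit of size $s^{O(k)}$ for $Q(\z_1,\z_2^q,\ldots,\z_m^{q^{m-1}})$. Setting $\z_1=\cdots=\z_m=\mathbf X$ gives $\size(P)\le s^{O(k)}$, contrary to the hypothesis when $c$ is large enough. Thus $\cH_Q$ is a hitting set, and by \eqref{eq:hs} its size is $q^{O(km)}\le(sd)^{O(k)}$.

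\medskip
In both cases the number of field operations is polynomial in the size bound. Over a finite field, the required extension can be found by exhaustive search. Over $\mathbb{Q}$, the matrices $\Adv_\tau$ and $\NW_y$ have integer entries of at most $Lu$ bits, and each $G_{\pi,y}$ is obtained by applying $m$ or fewer of them. So all numbers involved have polynomial bit length.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:const}]
For large $s$, let $d$ be the least integer with $d^\delta>s^{ck}$, or with $d^\delta>s^c$ in characteristic zero. Apply Theorem~\ref{thm:main} to $P_d$, whose individual degree is less than $d+1$. The hitting set has size $(s(d+1))^{ck}$, which is $s^{O(k^2/\delta)}$ and $s^{O(k/\delta)}$ respectively.
\end{proof}

\subsection{Application to bootstrapping of hitting sets}\label{sec:boot}

\begin{proof}[Proof of Corollary~\ref{cor:boot}]
The $k$-variate polynomials of individual degree less than $d$ form a space of dimension $d^k>|\cH|$. As in~\cite{HS80,Agr05}, solving a linear system gives a nonzero $P$ in this space that vanishes on $\cH$. Since $\cH$ is a hitting set, $\size(P)>S$. Now apply Theorem~\ref{thm:main}.
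\end{proof}

In particular, fix $k$ and $\delta>0$, and suppose that for all large $d$ one can explicitly hit the $k$-variate polynomials of individual degree less than $d$ and size $d^\delta$ with $d^k-1$ points. Taking $d=\lceil s^{ck/\delta}\rceil$ gives explicit hitting sets of size $\poly(s)$ for $\cC(s,s,s)$. Since $c$ does not depend on the field, the given points may lie in a finite extension of $\F$ that grows with $d$, as long as they hit circuits over that extension.

\paragraph{Tightness in characteristic zero.}
Let $s$ be large, and let $\cH\subseteq\F^s$ be a hitting set for $\cC(s,s,s)$ of size $N$, where $s\le N\le2^{\sqrt s-1}$. Put $d=\lfloor\sqrt s\rfloor$ and let $k$ be least with $d^k>N$. Then $k\le\sqrt s$ and $d^k\le N^2$. Some nonzero polynomial $P$ in the first $k$ variables, of individual degree less than $d$, vanishes on $\cH$. It has degree at most $kd\le s$, so $\size(P)>s$.

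Now apply Theorem~\ref{thm:main}(i) to $P$ with $s'=\lfloor s^{1/c}\rfloor$. We may assume $c\ge2$, so that $s'\le d$. We obtain a hitting set for $\cC(s',s',s')$ of size at most $d^{2ck}\le N^{4c}$. So throughout this range of $N$, constructing hitting sets and constructing hard polynomials of individual degree $s^{\Theta(1)}$ are equivalent up to polynomial changes in $s$ and $N$.

\subsection{Circuits of arbitrary degree}

Let $\F$ be algebraically closed of characteristic zero. A tuple of polynomials has \emph{border complexity} at most $S$ if it lies in the Zariski closure of the set of tuples computed by circuits of size $S$. The closure is taken in the finite-dimensional space of tuples of degree at most $2^S$. Let $\eta$ be a new variable, and let $\cO\subseteq\F(\eta)$ be the ring of rational functions with no pole at $\eta=0$.

\begin{lemma}\label{lem:limit}
Let the tuple $h$ have border complexity at most $S$. Let $\Gamma_\eta$ be a circuit of size $S'$ over $\F(\eta)$ that reads $h$ and the variables $\z$. Suppose that its outputs lie in $\cO[\z]$ and equal $h'$ at $\eta=0$. Then $h'$ has border complexity at most $S+S'$.
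\end{lemma}
\begin{proof}
Let $Z$ be the closed set of tuples of border complexity at most $S+S'$. For all but finitely many $\eta_0\in\F$, setting $\eta=\eta_0$ gives a circuit $\Gamma_{\eta_0}$ over $\F$. It acts on coefficient vectors as a polynomial map, and it sends tuples of size at most $S$ into $Z$. By continuity, $\Gamma_{\eta_0}(h)\in Z$. So any polynomial that vanishes on $Z$, evaluated at $\Gamma_\eta(h)$, is an element of $\cO$ with infinitely many zeros. It is therefore zero, and in particular it vanishes at $\eta=0$. Hence $h'\in Z$.
\end{proof}

The next lemma replaces Lemma~\ref{lem:root}. Following B\"urgisser~\cite{Bur04}, we perturb the equation so that the root becomes simple.

\begin{lemma}\label{lem:approx}
Under the hypotheses of Lemma~\ref{lem:root}, there is a circuit over $\F(\eta)$ of size $O(s\Delta^3)$ which, given $\Hom(g_1),\ldots,\Hom(g_{i-1})$, outputs elements of $\cO[\z]$ that equal $\Hom(g)$ at $\eta=0$.
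\end{lemma}
\begin{proof}
Use the notation of Section~\ref{sec:root}. Put $\widetilde H=\sum_jH_j\eps^j$ and $\gamma=g(\va)$, so that $H_0=(Y-\gamma)^eU_0\in\F[Y]$. Consider the polynomial equation
\[
\theta^e\cdot\widetilde U(\widetilde g+\eta\theta)=U_0(\gamma+\eta)
\]
in an unknown $\theta\in\cO[\z][[\eps]]$. Modulo $\eps$, it has the solution $\theta=1$. The derivative of the left-hand side with respect to $\theta$, at $\theta=1$ and $\eps=0$, is $eU_0(\gamma+\eta)+\eta U_0'(\gamma+\eta)$. This is a unit of $\cO$, since its value at $\eta=0$ is $eU_0(\gamma)\ne0$. By Hensel's lemma there is a solution with $\theta\equiv1\pmod\eps$.

Let $\psi=\widetilde g+\eta\theta=\sum_j\psi_j\eps^j$. Then $\psi_0=\gamma+\eta$, and each $\psi_j$ lies in $\cO[\z]$ and equals $g_{(j)}$ at $\eta=0$. Moreover,
\[
\widetilde H(\psi)=\eta^e\theta^e\,\widetilde U(\psi)=\eta^eU_0(\gamma+\eta),
\]
which does not depend on $\eps$. Taking the coefficient of $\eps^j$, for $j\ge1$, gives
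\[
H_0'(\gamma+\eta)\cdot\psi_j=-[\eps^j]\,\widetilde H\bigl(\psi_0+\psi_1\eps+\cdots+\psi_{j-1}\eps^{j-1}\bigr).
\]
Here $H_0'(\gamma+\eta)$ is a nonzero element of $\F(\eta)$, because $H_0$ is nonconstant and the characteristic is zero. For $j\le\Delta$, the right-hand side is computed with $O(s\Delta^2)$ gates by running the circuit for $C$ modulo $\eps^{j+1}$. Computing $\psi_1,\ldots,\psi_\Delta$ in turn proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:border}]
Suppose that $C\ne0$ has size at most $s$ and that $C\circ\Gen_P=0$. Follow the proof of Theorem~\ref{thm:rec} with $Q=P$, $m=k$, $\kappa=1$, $B=d$, $q=1$ and $D=\deg C$. The two preprocessing steps go through because $\F$ is infinite, and they use no gates.

In the induction, we bound the border complexity of $\Hom(v^r)$. Step~1 uses Lemma~\ref{lem:approx}, step~2 is not needed, and steps~3 and~4 are unchanged. Together they form a circuit over $\F(\eta)$ of size $O(sL^2\Delta^3)$. On input $\Hom(v^{r+1})$ and $\z$, its outputs lie in $\cO[\z]$ and equal $\Hom(v^r)$ at $\eta=0$. By Lemma~\ref{lem:limit}, each stage adds $O(sL^2\Delta^3)$ to the border complexity. So $P$ has border complexity $O(k\cdot sL^2\Delta^3)=O(sn^6d^7k^4)$, contrary to the hypothesis when $c$ is large enough.
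\end{proof}

\section{Open Problems}

\begin{itemize}
\item In small characteristic, Theorem~\ref{thm:main} needs hardness $s^{ck}$. Does hardness $s^c$ suffice when $k$ grows? This seems tied to the problem of taking $p$-th roots of circuits in many variables.
\item Our hitting sets have size polynomial in the number $d^k$ of coefficients when $d\ge s^{\Omega(1)}$. For an exponentially hard multilinear polynomial they have size $s^{O(\log s)}$, as in~\cite{KI04}. Does that hypothesis imply hitting sets of polynomial size?
\item The reconstruction reuses intermediate results many times, so it does not apply to formulas or algebraic branching programs. Is there an analogue of Corollary~\ref{cor:boot} for these models?
\item Does Theorem~\ref{thm:border} hold with ordinary circuit size in place of border complexity?
\end{itemize}

\end{document}
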